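\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
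\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{The Brauer group of the equivariant sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Brauer group of the category of genuine $G$-spectra for every
finite group $G$. The main step is a Morita theorem: over the $p$-adic sphere,
every equivariant Azumaya algebra is Morita equivalent to one which is a retract
of the suspension spectrum of a finite $G$-set. These algebras turn out to be
the unique lifts of the Dade algebras of modular representation theory.

Although the sphere spectrum has trivial Brauer group, the equivariant group is
often nonzero. It is finitely generated, and it is infinite exactly when $G$ has
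a subquotient $C_{pq}\times C_{pq}$ for distinct primes $p$ and $q$. For a
$p$-group it is the quotient of the Dade group over $\Fp$ by the relative
syzygies. Thus it vanishes for $p$-groups of odd order, and it has order $2$ for
the quaternion group of order $16$.
\end{abstract}

\maketitle

\section*{Introduction}

Azumaya algebras were brought into stable homotopy theory by Baker and
Lazarev~\cite{BL}, who showed that $KU/2$ is such an algebra over $2$-adic
$K$-theory and proposed a theory of topological Brauer groups. These groups were
set up in~\cite{BRS}, and they classify the twisted forms of a stable homotopy
theory. The first case to consider is that of spectra themselves, and there no
twisting is possible: building on work of To\"en~\cite{Toen}, Antieau and
Gepner~\cite{AG} proved that $\Br(\Sph)=0$. Later calculations have concentrated
on periodic ring spectra \cite{GL,HL,AMS,Mor}.

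In this paper we classify the twisted forms of the category $\Sp^G$ of genuine
$G$-spectra, where $G$ is any finite group. The Picard group of this category has
a long history \cite{tDP,Bauer,FLM,Krause}. Equivariant Brauer spectra are
constructed in \cite[\S8.6]{KMZ}, but we know of no earlier calculation of
$\Br(\Sp^G)$ for a nontrivial group.

The answer comes from modular representation theory. The \emph{Dade group} $D(P)$
of a $p$-group classifies its endo-permutation modules~\cite{Dade}. Puig
described it in terms of algebras, by analogy with the Brauer group~\cite{Puig},
and Bouc~\cite{Bouc06} determined it, building on the work of Carlson and
Th\'evenaz on endotrivial modules~\cite{CT}. We prove that Puig's algebras lift
uniquely to the $p$-adic equivariant sphere, that the lifts represent all Brauer
classes there, and that the new Morita equivalences between them are exactly
those given by relative syzygies. In working one isotropy type at a time we
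follow Krause's approach to the Picard group~\cite{Krause}, and the idea of
lifting a generator from the residue field is To\"en's.

Assembling the primes gives our main result, Theorem~\ref{thm:main}. It expresses
$\Br(\Sp^G)$ as a direct sum of two groups. The first is an explicit cokernel,
which measures the failure of the Borel--Smith conditions at different primes to
be independent. The second is an elementary abelian $2$-group arising from the
exotic endotrivial modules of quaternion groups. In particular $\Br(\Sp^G)$ is
finitely generated and
\[
\rank\Br(\Sp^G)=\sum_{(H)}\max\{\nu(H)-1,\,0\},
\]
where the sum is over conjugacy classes of subgroups and $\nu(H)$ is the number
of noncyclic Sylow subgroups of $H/[H,H]$. The smallest group with a nontrivial
Brauer class is $C_6$. For a $p$-group $P$ we obtain
\[
\Br(\Sp^P)\cong D(P)/D^{\Omega}(P),
\]
where the Dade group is taken over $\Fp$ and $D^\Omega(P)$ is generated by the
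relative syzygies. So Bouc's theorem that $D=D^\Omega$ for odd $p$ is equivalent
to the absence of twisted forms of $\Sp^P$, while the exceptional modules at the
prime $2$ give
\[
\Br(\Sp^{Q_{16}})\cong\Z/2.
\]

\subsection*{Notation and conventions}

Throughout, $G$ is a finite group and $W_H=N_G(H)/H$. We write $C(G)$ for the
group of integer valued functions on conjugacy classes of subgroups. A
\emph{section} is a quotient $K/L$ of a subgroup. We denote by $O^p(H)$ the
smallest normal subgroup of $p$-power index, and call $J$ \emph{$p$-perfect} if
$O^p(J)=J$. When a prime $p$ is fixed, $J$ runs over representatives of the
conjugacy classes of $p$-perfect subgroups and $S_J$ is a Sylow $p$-subgroup of
$W_J$.

We work with $\infty$-categories. Algebras are $E_1$, and commutative algebras
are $E_\infty$. For a commutative $\Sph$-algebra $R$ put
$\cC_R=\Sp^G\otimes\Mod_R$, and abbreviate $\cC_{\Sph_p}$ to $\cC_p$, where
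$\Sph_p$ is the $p$-complete sphere. We use the following standard facts
\cite{LMS,MNN}. Compact and dualizable objects of $\cC_R$ coincide; we write
$X^*$ for the dual. The geometric fixed point functors
$\Phi^H\colon\cC_R\to\Mod_R$ are symmetric monoidal, carry actions of $W_H$, and
jointly detect equivalences and connectivity. If $R$ is connective and $T,T'$ are
finite $G$-sets, then $[R\wedge T_+,R\wedge T'_+]$ is the Grothendieck group of
spans $T\leftarrow U\to T'$, tensored with $\pi_0R$, and $\Phi^H$ passes to the
fixed points of a span.

An algebra $A$ in $\cC_R$ is \emph{Azumaya} if it is dualizable, the functor
$A\wedge-$ is conservative, and $A\wedge A^\op\to\F(A,A)$ is an equivalence. As in
\cite{BRS}, the second condition replaces the locality condition of \cite{BL}.
The group $\Br(\cC_R)$ consists of Azumaya algebras up to Morita equivalence. By
a \emph{twisted form} of $\cC_R$ we mean a compactly generated $\cC_R$-linear
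category which is invertible under the tensor product. We take the following
from \cite[\S3]{AG}, \cite[\S5]{GL} and \cite[\S2]{HL}.
\begin{itemize}
\item[(M1)] The assignment $A\mapsto\Mod_A$ identifies $\Br(\cC_R)$ with $\pi_0$ of
the space $\mathbf{Br}(\cC_R)$ of twisted forms. The loop space of
$\mathbf{Br}(\cC_R)$ is the Picard space.
\item[(M2)] A module over an Azumaya algebra is compact if and only if its
underlying object is compact.
\item[(M3)] If $X$ is a compact object of a twisted form $\cD$, then
$\F(X,-)\colon\cD\to\cC_R$ commutes with base change. If this functor is
conservative, then $\End(X)=\F(X,X)$ is Azumaya and $\cD\simeq\Mod_{\End(X)}$.
\end{itemize}
For connective $R$, the non-equivariant group $\Br(R)$ is
$H^1_{\textup{\'et}}(\pi_0R;\Z)\oplus H^2_{\textup{\'et}}(\pi_0R;\mathbb{G}_m)$
by~\cite{AG}. In particular $\Br(\Sph_p)=0$ and $\Br(\Sph[1/N])=\Br(\Z[1/N])$. The
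Picard groups of these two rings are infinite cyclic, generated by suspension.

\section{Equivariant Morita theory}\label{sec:Morita}

Fix a prime $p$. In this section we show that every twisted form of $\cC_p$ has a
progenerator, in a sense close to the classical one. We let $R$ denote a
connective commutative $\Sph_p$-algebra whose homotopy groups are finitely
generated over $\Z_p$ and for which $\pi_0R$ is a nonzero quotient of $\Z_p$. We
write $\overline{Y}=Y\wedge_RH\Fp$. An object of $\cC_R$ is \emph{projective} if it
is a retract of $R\wedge T_+$ for a finite $G$-set $T$.

\begin{lem}\label{lem:cells}
Let $Y\in\cC_R$ be bounded below and $p$-complete, with $\overline{Y}$ compact.
Then $Y$ is built from suspensions of projective objects by finitely many
extensions, and so is compact. If $Y$ and $\overline{Y}{}^*$ are connective, then
$Y$ is projective.
\end{lem}
\begin{proof}
We may assume that $Y$ is connective. We use induction on an integer $b\geq0$ for
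which $\overline{Y}{}^*$ is $(-b)$-connective. The groups $\pi_0^HY$ are derived
$p$-complete and $\pi_0^HY/p=\pi_0^H\overline{Y}$ is finite, so they are finitely
generated. Hence there is a map $F=R\wedge T_+\to Y$ whose fibre $Y'$ is
connective. If $b>0$, then the dual of $\overline{Y'}$ is $(1-b)$-connective and
the inductive hypothesis applies to $Y'$.

If $b=0$, then
$[\overline{Y},\Sigma\overline{Y'}]=\pi_{-1}^G(\overline{Y}{}^*\wedge\overline{Y'})=0$,
so $\overline{Y}$ is a retract of $\overline{F}$. The corresponding idempotent in
$[\overline{F},\overline{F}]=[F,F]/p$ lifts to the finite $\Z_p$-algebra $[F,F]$.
This gives a retract $F'$ of $F$ and a map $F'\to Y$ which reduces to an
equivalence. Its cofibre is connective and $p$-complete and has trivial
reduction, so it is trivial.
\end{proof}

Let $\cD$ be a twisted form of $\cC_p$. Its base change along $\Phi^H$ is a twisted
form of $\Mod_{\Sph_p}$. It is therefore equivalent to $\Mod_{\Sph_p}$, and the
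equivalence is unique up to homotopy and suspension.

\begin{defi}
A \emph{grading} of $\cD$ is a choice of homotopy class of such an equivalence
for each conjugacy class of subgroups. It provides functors
$\Phi^H\colon\cD_R\to\Mod_R$ on each base change $\cD_R$. A \emph{progenerator} of
$\cD_R$ is a compact object $X$ such that every $\Phi^HX$ is a nonzero finite
wedge of copies of $R$.
\end{defi}

The gradings of $\cD$ form a torsor under $C(G)$. For $n\in C(G)$ let $\cC_p[n]$
denote $\cC_p$, graded so that the geometric $H$-fixed points of a progenerator
are wedges of $n(H)$-spheres. Writing $\Br^{\mathrm{gr}}(\cC_p)$ for the group of
graded twisted forms up to equivalence, we obtain an exact sequence
\begin{equation}\label{eq:graded}
\Pic(\cC_p)\xrightarrow{\ \dim\ }C(G)\lra\Br^{\mathrm{gr}}(\cC_p)\lra\Br(\cC_p)\lra0.
\end{equation}
Here $\dim X$ records the dimensions of the spheres $\Phi^HX$.

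\begin{lem}\label{lem:progen}
Progenerators of $\cC_p=\cC_p[0]$ are projective. If $X$ is a progenerator of a
graded twisted form $\cD$, then $\End(X)$ is a projective Azumaya algebra and
$\cD\simeq\Mod_{\End(X)}$.
\end{lem}
\begin{proof}
A progenerator of $\cC_p$ and its dual are connective, so Lemma~\ref{lem:cells}
gives the first claim. By (M3) we have $\Phi^H\F(X,Y)\simeq\F(\Phi^HX,\Phi^HY)$.
Thus $\End(X)$ is a progenerator of $\cC_p$. If $\F(X,Y)=0$, then all $\Phi^HY$
vanish. The same formula then gives $\F(X',Y)=0$ for every compact $X'$, so
$Y=0$. Now apply (M3).
\end{proof}

\begin{theorem}\label{thm:progen}
Every graded twisted form $\cD$ of $\cC_p$ has a progenerator.
\end{theorem}
\begin{proof}
We first construct one over $k=H\Fp$. For a family $\cF$ of subgroups let
$\cQ_\cF$ be the localization $\widetilde{E}\cF\wedge\cD_k$. We show by descending
induction on $\cF$ that $\cQ_\cF$ has a compact object $X$ such that $\Phi^KX$ is
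nonzero and concentrated in degree $0$ for all $K\notin\cF$. For the family of all
subgroups take $X=0$. Suppose that the claim holds for $\cF'$, let $H$ be maximal
in $\cF'$, and let $\cF$ be obtained by removing its conjugates.

The functor $\Phi^H\colon\cQ_\cF\to\Mod_k$ is restriction from $G$ to $H$, since
$\cF$ restricts to the family of proper subgroups of $H$. By the Wirthm\"uller
isomorphism its left and right adjoints agree. Let $Z$ be their value on $k$.
Then $Z$ is compact and
\begin{equation}\label{eq:Z}
[\Sigma^jZ,Y]=\pi_j\Phi^HY,\qquad [Y,\Sigma^jZ]=\Hom(\pi_j\Phi^HY,\Fp).
\end{equation}
Moreover $\Phi^HY\wedge_kZ\simeq G/H_+\wedge Y$. Take $Y$ compact with
$\Phi^HY\neq0$, apply geometric fixed points and compare Poincar\'e polynomials.
We find that $\Phi^HZ$ is concentrated in degree $0$, where it has dimension
$|W_H|$, and that $\Phi^KZ=0$ for $K\notin\cF'$.

The kernel of $\cQ_\cF\to\cQ_{\cF'}$ is generated by the objects $G/H_+\wedge Y$,
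hence by $Z$. By \eqref{eq:Z} it is the derived category of an ordinary finite
dimensional algebra. Such an algebra has $K_{-1}=0$, so the functor
$\cQ_\cF\to\cQ_{\cF'}$ is surjective on $K_0$ of compact objects~\cite{Schl}. By
Thomason's theorem~\cite{Thomason} it is surjective on compact objects
themselves. Let $X\in\cQ_\cF$ be a compact lift of the object given by induction.

Suppose that the lowest homotopy group of $\Phi^HX$ is in degree $j<0$. By
\eqref{eq:Z} there is a map $\Sigma^jZ^{\oplus a}\to X$ which is surjective on
$\pi_j\Phi^H$. Passing to its cofibre raises the lowest degree. After finitely
many steps $\Phi^HX$ is connective. If its highest homotopy group is in degree
$j>0$, we pass to the fibre of a map $X\to\Sigma^jZ^{\oplus a}$ which is injective
on $\pi_j\Phi^H$. This lowers the highest degree and preserves connectivity.
Eventually $\Phi^HX$ is concentrated in degree $0$, and adding a copy of $Z$ makes
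it nonzero. None of this changes $\Phi^KX$ for $K\notin\cF'$. The induction is
complete, and the empty family gives a progenerator of $\cD_k$.

Next let $R'\to R$ be a square-zero extension with connective fibre $I$, so that
$R'$ is the pullback of two sections $d_0,d_1\colon R\to R\vee\Sigma I$. Let $X$ be
a progenerator of $\cD_R$. The fibre of $\F(d_0^*X,d_1^*X)\to\End(X)$ is
$\Sigma I\wedge_R\End(X)$, which is $1$-connective. So the identity lifts to a map
$d_0^*X\to d_1^*X$, necessarily an equivalence. Use it to form the pullback
$X'=X\times_{d_1^*X}X$ in $\cD_{R'}$.

Regard the objects of $\cD$ as modules over an Azumaya algebra. The underlying
object of $X'$ is bounded below and $p$-complete. Categorical fixed points commute
with limits and with base change in $R$. Hence Milnor patching for bounded below
modules \cite[Theorem~16.2.0.2]{SAG} gives $X'\wedge_{R'}R\simeq X$. By
Lemma~\ref{lem:cells} and (M2), $X'$ is compact, and by Nakayama's lemma it is a
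progenerator.

In this way we obtain compatible progenerators $X_m$ over the rings $H\Z/p^m$,
and they are uniformly bounded below. Their limit is bounded below and
$p$-complete. It reduces to $X_1$, because the tower
$H\Z/p^m\wedge_{H\Z_p}H\Fp$ is pro-equivalent to $H\Fp$. As before it is a
progenerator over $H\Z_p$. Finally we repeat the argument along the Postnikov
tower of $\Sph_p$. There the limit has the correct reduction because the
connectivity of the transition maps tends to infinity.
\end{proof}

\begin{rem}
The grading in Theorem~\ref{thm:progen} is arbitrary. Thus a single Brauer class
is represented by a projective algebra for every element of a $C(G)$-torsor.
These algebras are usually not Morita equivalent through projective bimodules,
and this is how relative syzygies will enter.
\end{rem}

\section{Dade algebras}\label{sec:Dade}

This section is purely algebraic; for background see \cite[\S\S27--29]{Th} and
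\cite{BT}. Let $W$ be a finite group with Sylow $p$-subgroup $S$. A finitely
generated module over $\Fp W$ or $\Z_pW$ is a \emph{$p$-permutation module} if it
is a summand of a permutation module, or equivalently if it has a basis permuted
by $S$. Its \emph{Brauer quotient} at a $p$-subgroup $Q$ is
\[
M(Q)=M^Q\Big/\Big(pM^Q+\sum_{Q'<Q}\mathrm{Tr}_{Q'}^QM^{Q'}\Big).
\]
The fixed elements of a $Q$-stable basis of $M$ form a basis of $M(Q)$, and the
functor $M\mapsto M(Q)$ is symmetric monoidal.

\begin{defi}
A \emph{Dade $W$-algebra} is a matrix algebra $A$ over $\Fp$, with an action of $W$
by algebra automorphisms, which is a $p$-permutation module with $A(S)\neq0$. We
write $D(W)$ for the group of Dade $W$-algebras under tensor product, modulo the
algebras $\End(M)$ where $M$ is a $p$-permutation module with $M(S)\neq0$.
\end{defi}

For a $p$-group $P$ this is the Dade group over $\Fp$. In that case every Dade
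algebra is $\End(V)$ for a module $V$, and $V,V'$ have the same class if and only
if $\Hom(V,V')$ is a permutation module. Restriction, tensor induction and
transport along isomorphisms make $D$ a Mackey functor on $p$-groups. So is $C$,
regarded as the dual of the Burnside functor by means of the basis of orbits.

Let $T$ be a finite $G$-set none of whose fixed sets $T^H$ is a single point.
Define $\omega_T\in C(G)$ by setting $\omega_T(H)=1$ if $T^H$ is nonempty and
$\omega_T(H)=0$ otherwise. Taking $T=G/K\sqcup G/K$ shows that these functions
generate $C(G)$. The \emph{relative syzygy} $\Omega_T$ is the kernel of the
augmentation $\Fp T\to\Fp$, and we put $\Omega_\emptyset=\Fp$.

\begin{defi}
A function $n\in C(G)$ is \emph{Borel--Smith at $p$} if the following hold.
\begin{enumerate}
\item For each section $K/L\cong C_p\times C_p$, with intermediate subgroups
$L_0,\dots,L_p$,
\[
\theta_{K/L}(n):=n(L)-\sum_{i=0}^pn(L_i)+p\,n(K)=0.
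\]
\item If $p$ is odd and $K/L\cong C_p$, then $n(L)-n(K)$ is even.
\item If $p=2$ and $K/L$ is $C_4$ or $Q_8$, with subgroup $L'/L$ of order $2$, then
$n(L)-n(L')$ is divisible by $2$ or $4$ respectively.
\end{enumerate}
\end{defi}

The next theorem is our one deep input from representation theory. Part (a) is
from~\cite{Bouc04}, part (b) is the main theorem of~\cite{BY}, and part (c) is in
\cite[\S\S7--10]{Bouc06}.

\begin{theorem}[Bouc, Bouc--Yal\c{c}\i n]\label{thm:Bouc}
Let $P$ range over finite $p$-groups.
\begin{itemize}
\item[(a)] There is a morphism of Mackey functors $\Omega\colon C(P)\to D(P)$ with
$\Omega(\omega_T)=[\End(\Omega_T)]$.
\item[(b)] Its kernel consists of the functions which are Borel--Smith at $p$.
\item[(c)] Let $D^\Omega(P)$ be its image and $\Ex(P)=D(P)/D^\Omega(P)$. If $p$ is
odd, then $\Ex(P)=0$. If $p=2$, then $D(P)\to\Ex(P)$ splits and
$\Ex(P)\cong(\Z/2)^{e(P)}$, where $e(P)$ is the number of simple $\Q P$-modules whose
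endomorphism algebra is noncommutative and has centre larger than $\Q$.
\end{itemize}
\end{theorem}

In the terminology of~\cite{Bouc06}, the modules counted by $e(P)$ are those of
type $Q_{2^m}$ with $m\geq4$. The type $Q_8$ is absent because $\mathbb{F}_2$ has no
primitive cube root of unity.

\begin{lem}\label{lem:extend}
A $\Z[1/p]$-valued function $n$ on the conjugacy classes of cyclic subgroups of a
$p$-group $P$ extends uniquely to a function $n'\in C(P)[1/p]$ on which all
$\theta_{K/L}$ vanish.
\end{lem}
\begin{proof}
A noncyclic $p$-group has a quotient $C_p\times C_p$, so the relations determine
$n'$ recursively, with division only by $p$. A rational solution exists: the
functions $Q\mapsto\dim V^Q$ of rational representations satisfy the relations,
and their restrictions span the rational functions on classes of cyclic subgroups.
\end{proof}

If $F$ is a Mackey functor on $p$-groups, an element $x\in F(S)$ is \emph{stable} if
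its restrictions along the inclusion $Q\to S$ and along any map $Q\to S$ induced
by conjugation in $W$ agree, for all $Q\leq S$. We write $F(S)^\st$ for the group
of stable elements. Thus $C(S)^\st$ is the group of functions on $W$-conjugacy
classes of $p$-subgroups. The next result is a variant of those in
\cite{Urfer,Lassueur}.

\begin{prop}\label{prop:DW}
There is an isomorphism $D(W)\cong H^2(W;\Fp^\times)\oplus D(S)^\st$, given by the
class of the associated projective representation and by restriction.
\end{prop}
\begin{proof}
If both invariants of $A$ vanish, then $A=\End(V)$ for an $\Fp W$-module $V$ whose
restriction to $S$ is a permutation module. So $A$ has trivial class.

A class $\alpha\in H^2(W;\Fp^\times)$ is trivial on $S$, so the twisted group algebra
contains $\Fp S$. The module induced from the trivial $\Fp S$-module has
endomorphism algebra with invariants $(\alpha,0)$. Now let $V$ represent
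$x\in D(S)^\st$ and let $U$ be the induced $\Fp W$-module. By the Mackey formula and
stability, $U|_S$ is a sum of modules induced from subgroups $Q$, each from a
module of class $x|_Q$, and one of the summands is $V$. It follows that
$\End(U)|_S$ and $\Hom(V,U|_S)$ are permutation modules. So $\End(U)$ is a Dade
algebra with invariants $(0,x)$.
\end{proof}

\begin{prop}\label{prop:stable}
The sequence
\[
C(S)^\st\xrightarrow{\ \Omega\ }D(S)^\st\lra\Ex(S)^\st\lra0
\]
is exact. Every element of $\Ex(S)^\st$ lifts to an element of $D(S)^\st$ killed
by~$2$.
\end{prop}
\begin{proof}
First localize at $p$. The $(S,S)$-biset $W$ defines, by the double coset formula,
an operator $t$ on $F(S)$ which is natural in the Mackey functor $F$ and takes
values in $F(S)^\st$. On stable elements $t$ is multiplication by the $S$-set $W/S$.
The $p$-local Burnside ring of $S$ is local and finite over $\Z_{(p)}$, and $|W/S|$
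is prime to $p$. So $[W/S]$ is a unit whose inverse is a polynomial in $[W/S]$.
Hence $tF(S)=F(S)^\st$, and passing to stable elements preserves surjections.
Apply this to $C\to D^\Omega$ and to the map from the $2$-torsion of $D$ onto $\Ex$.

Now invert $p$, so that $\Ex$ vanishes. The kernel of $\Omega$ then consists of the
functions which are killed by all $\theta_{K/L}$ and, if $p$ is odd, are constant
modulo $2$. Suppose that $\Omega(n)$ is stable. Let $n'$ be the function which
Lemma~\ref{lem:extend} produces from the values of $n$ on cyclic subgroups. Then
$n-n'$ depends only on $\Omega(n)$, compatibly with restriction, so it is stable.
For $p=2$ we have $\Omega(n')=0$ and are done. For odd $p$ let $m$ be the
$\{0,1\}$-valued function on cyclic subgroups with $m(Q)\equiv n(Q)-n(1)$ modulo $2$.
This too is stable, and so is $m'$. The function $n'-m'$ is constant modulo $2$ on
cyclic subgroups, hence on all subgroups by the relations. Thus
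$\Omega(n)=\Omega(n-n'+m')$.
\end{proof}

\section{Azumaya algebras over the $p$-adic sphere}\label{sec:local}

We now bring the two previous sections together. Let $\cP$ be the homotopy
category of projective objects of $\cC_p$, and for $X\in\cP$ let $\phi^HX$ be the
$p$-permutation $\Z_pW_H$-module $\pi_0\Phi^HX$. If the section $K/L$ is a
$p$-group, there is a natural isomorphism
\begin{equation}\label{eq:Brauer}
(\phi^LX)(K/L)\cong\phi^KX/p.
\end{equation}
Indeed, for $X=\Sph_p\wedge T_+$ both sides have basis $T^K$, and naturality for
spans is the congruence $|U^L|\equiv|U^K|$ modulo $p$ for finite $K$-sets $U$.
Counting fixed basis elements, we deduce that
\begin{equation}\label{eq:trace}
\tr(g\mid\phi^HX)=\rank\phi^{\langle H,g\rangle}X
\qquad\text{for $g\in W_H$ of $p$-power order.}
\end{equation}

Let $\Psi$ be the symmetric monoidal functor $X\mapsto(\phi^JX/p)_J$ from $\cP$ to
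the product of the categories of $p$-permutation $\Fp W_J$-modules. In the language
of projective Mackey functors, the following is essentially due to Th\'evenaz and
Webb~\cite{TW}.

\begin{lem}\label{lem:Psi}
The functor $\Psi$ is full, conservative and essentially surjective.
\end{lem}
\begin{proof}
It is conservative by \eqref{eq:Brauer} with $L=O^p(K)$. The idempotents of Dress
in the $p$-adic Burnside ring~\cite{Dress} map to the projections onto the
factors, so we may treat one $J$ at a time.

If $O^p(K)=J$, then $J$ is the only conjugate of $J$ contained in $K$, so
$(G/K)^J=N_G(J)/K$. The $W_J$-maps $\Fp T^J\to\Fp T'^J$ are spanned by the orbit sums
of pairs $(t,t')\in T^J\times T'^J$. Let $K/J$ be a Sylow $p$-subgroup of the
stabilizer of such a pair. The span $T\leftarrow G/K\to T'$ defined by the pair
induces a unit multiple of its orbit sum. Hence $\Psi$ is full. Every
$p$-permutation module is a summand of a sum of modules $\Fp[N_G(J)/K]$ with
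$O^p(K)=J$, and idempotents lift along surjections of finite $\Z_p$-algebras. So
$\Psi$ is essentially surjective.
\end{proof}

\begin{prop}\label{prop:lift}
For every family of Dade $W_J$-algebras $A_J$ there is a projective algebra $A$ in
$\cC_p$ with $\Psi A\cong(A_J)_J$. It is unique up to equivalence, and it is Azumaya.
\end{prop}
\begin{proof}
We first show that $A_J$ is separable as an algebra in $\Fp W_J$-modules. Choose an
$S_J$-stable basis. Since $A_J(S_J)\neq0$, some fixed basis element has nonzero
coefficient in $1$. Averaging its coordinate function over $W_J/S_J$ and rescaling
gives an invariant functional $f$ with $f(1)=1$. The element of
$A_J\otimes A_J^\op\cong\End(A_J)$ corresponding to $a\mapsto f(a)1$ is an invariant
separability idempotent.

Let $\cK$ be the ideal of maps killed by $\Psi$. It contains $p$, and by
Lemma~\ref{lem:Psi} it lies in the radical. The category $\cP$ has an additive
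generator whose endomorphism ring is finite over $\Z_p$, so its groups of maps are
complete for the filtration by the powers $\cK^m$. These are tensor ideals, and
$\cK^a\wedge\cK^b\subseteq\cK^{a+b}$.

Choose an object $A\in\cP$ lifting $(A_J)$. The obstruction to lifting an
associative product on $A$ from $\cP/\cK^m$ to $\cP/\cK^{m+1}$ lies in $H^3$ of the
Hochschild complex
\[
(\cK^m/\cK^{m+1})(A^{\wedge\bullet},A).
\]
The obstruction to lifting an isomorphism between two products lies in $H^2$. The
separability idempotent contracts this complex in positive degrees. So the product
lifts to $\cP$, uniquely up to isomorphism. The lift has a unit, because left and
right multiplication by any lift of the unit are isomorphisms.

The map $A\wedge A^\op\to\F(A,A)$ is an isomorphism in $\cP$ since $\Psi$ is
conservative. The functionals $f$ lift to a retraction of the unit, so $A$ is
separable in $\cP$, as above. By Ramzi's theorem~\cite{Ramzi}, a separable algebra in
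the homotopy category of an additive symmetric monoidal $\infty$-category refines
to an $E_1$-algebra, uniquely up to equivalence. Finally, \eqref{eq:Brauer} shows
that every $\Phi^HA$ is a nonzero wedge of copies of $\Sph_p$, so $A\wedge-$ is
conservative.
\end{proof}

Put $\Ex_p(G)=\bigoplus_J\Ex(S_J)^\st$, with stability taken in $W_J$. This group is
zero unless $p=2$ and $G$ has a section isomorphic to $Q_{16}$.

\begin{theorem}\label{thm:local}
Sending a graded twisted form with progenerator $X$ to $\Psi\End(X)$ defines an
isomorphism
\[
\Br^{\mathrm{gr}}(\cC_p)\cong\bigoplus_JD(W_J).
\]
It induces an isomorphism
\[
\Br(\cC_p)\cong\bigoplus_JH^2(W_J;\Fp^\times)\ \oplus\ \Ex_p(G).
\]
The dimension functions of invertible objects of $\cC_p$ are precisely the
functions which are Borel--Smith at $p$.
\end{theorem}
\begin{proof}
A progenerator $X$ exists by Theorem~\ref{thm:progen}. Each component of
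$\Psi\End(X)$ is a matrix algebra, and it is a Dade algebra by \eqref{eq:Brauer}. If
$X'$ is another progenerator, then $M=\F(X',X)$ is a progenerator of $\cC_p$. The
algebra map $\End(X)\wedge\End(X')^\op\to\End(M)$ is an equivalence, as can be
checked on geometric fixed points. So the class of $\Psi\End(X)$ is independent of
$X$. It is clearly additive for tensor products.

Suppose that this class is zero. By Lemma~\ref{lem:Psi}, after smashing $X$ with a
progenerator of $\cC_p$ we have $\Psi\End(X)\cong\Psi\End(M)$ for a progenerator $M$
of $\cC_p$. By Proposition~\ref{prop:lift}, $\End(X)\simeq\End(M)$. Then
Lemma~\ref{lem:progen} gives an equivalence $\cD\simeq\cC_p$ carrying $X$ to $M$,
which therefore preserves gradings. This proves injectivity. For surjectivity,
let $A$ be as in Proposition~\ref{prop:lift}. Each $\Phi^HA$ is both a wedge of copies
of $\Sph_p$ and the endomorphism algebra of a compact $\Sph_p$-module. That module
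must be a wedge of spheres of a single dimension. So $\Mod_A$ has a grading for
which $A$ is a progenerator.

We next identify the map $C(G)\to\Br^{\mathrm{gr}}(\cC_p)$ in \eqref{eq:graded}.
Writing a subgroup $H$ as a $p$-subgroup of the Weyl group of $O^p(H)$ gives
$C(G)=\bigoplus_JC(S_J)^\st$. For a $G$-set $T$ as in Section~\ref{sec:Dade}, let $M_T$
be the cofibre of $\Sph_p\wedge T_+\to\Sph_p$. Then $\Phi^HM_T$ is a $0$-sphere if
$T^H$ is empty, and a wedge of $|T^H|-1$ circles otherwise. So $M_T$ is a
progenerator of $\cC_p[\omega_T]$, and the $J$-component of $\Psi\End(M_T)$ is
$\End(\Omega_{T^J})$. In the decomposition of Proposition~\ref{prop:DW}, our map is
therefore the sum of the maps
\[
(0,\Omega)\colon C(S_J)^\st\lra H^2(W_J;\Fp^\times)\oplus D(S_J)^\st.
\]
Its cokernel is given by Proposition~\ref{prop:stable} and its kernel by
Theorem~\ref{thm:Bouc}(b). For the kernel, note that $O^p(K)=O^p(L)$ whenever $K/L$
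is a $p$-group.
\end{proof}

The last assertion is a spectral counterpart of Miller's classification of
endotrivial complexes~\cite{Miller}. We will need the orientation characters as
well as the dimensions. For $B=\Z$ or $\Z_p$ put
\[
\Lambda(G,B)=C(G)\oplus\bigoplus_{(H)}\Hom(W_H,B^\times).
\]
We write its elements as $(n,\chi)$, and regard $\chi$ as a conjugation invariant
family of characters $\chi_H$ of the groups $N_G(H)$. An invertible object $X$ of
$\cC_p$ gives such a pair, where $n=\dim X$ and $\chi_H$ is the action on
$\pi_{n(H)}\Phi^HX$.

Suppose that $p$ is odd, that $n$ is Borel--Smith at $p$, and that $K/L$ is an
elementary abelian $p$-group. Define
\[
e_{K/L}(n)=\prod_\lambda\lambda^{(n(\ker\lambda)-n(K))/2},
\]
where $\lambda\colon K\to\Fp$ runs over one nonzero element from each line of
$\Hom(K/L,\Fp)$. The product is formed in the fraction field of the symmetric
algebra on that space. The group $N_G(K)\cap N_G(L)$ acts on this field, through
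the contragredient of conjugation, and multiplies $e_{K/L}(n)$ by scalars. We
identify $\Fp^\times$ with the roots of unity in $\Z_p$.

\begin{defi}\label{defi:BS}
The subgroup $\BS_p(G)\subseteq\Lambda(G,\Z_p)$ consists of the pairs $(n,\chi)$ such
that $n$ is Borel--Smith at $p$ and the following holds.
\begin{itemize}
\item If $p=2$, then $\chi_H(g)=(-1)^{n(H)-n(\langle H,g\rangle)}$ for all $H$ and all
$g\in W_H$ of $2$-power order.
\item If $p$ is odd, then $g\cdot e_{K/L}(n)=\chi_K(g)\chi_L(g)^{-1}e_{K/L}(n)$ for all
elementary abelian $p$-sections $K/L$ and all $g\in N_G(K)\cap N_G(L)$.
\end{itemize}
\end{defi}

Conditions of this kind occur for homotopy representations in~\cite{Bauer} and
for Dade groups in~\cite{GY}.

\begin{prop}\label{prop:Pic}
The image of $\Pic(\cC_p)\to\Lambda(G,\Z_p)$ is $\BS_p(G)$.
\end{prop}
\begin{proof}
Let $X$ be invertible, with invariants $(n,\chi)$. By Lemma~\ref{lem:cells},
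formula \eqref{eq:trace} extends additively to all compact objects, with Lefschetz
numbers and Euler characteristics in place of traces and ranks. For $p=2$ this is
the required condition. It determines $\chi$ from $n$, so
Theorem~\ref{thm:local} finishes this case.

Let $p$ be odd, let $E=K/L$ be elementary abelian, and write $H^*_E$ for mod $p$
Borel cohomology. Identify linear forms with their Bocksteins in $H^2(BE)$. For
$L\leq L'\leq K$, the module $H^*_E(\Phi^{L'}X)$ is free over $H^*(BE)$ on a Thom class
$u_{L'}$ of degree $n(L')$. The localization theorem \cite[III.3]{tD}, which extends
from finite complexes to compact objects, identifies $H_E^*(\Phi^LX)$ with
$H^*_E(\Phi^{L'}X)$ after inverting the linear forms that do not vanish on $L'$.

Thus $u_L=e\,u_K$ for a unit $e$ in the ring obtained by inverting all nonzero
linear forms. Modulo nilpotents, $e$ is a scalar times a product of powers of
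linear forms. For $L'=\ker\lambda$, the ratio of $u_L$ to $u_{L'}$ is a unit before
$\lambda$ is inverted. The ratio of $u_{L'}$ to $u_K$ comes from $K/L'\cong C_p$, so it
is a scalar multiple of $\lambda^{(n(L')-n(K))/2}$. Hence $e=e_{K/L}(n)$ up to scalars
and nilpotents. An element $g\in N_G(K)\cap N_G(L)$ multiplies $u_L$ by
$\chi_L(g)^{-1}$ and $u_K$ by $\chi_K(g)^{-1}$. Therefore $(n,\chi)\in\BS_p(G)$.

Conversely, the Frattini series of $H/O^p(H)$ is invariant under $N_G(H)$. So an
element of $\BS_p(G)$ is determined by $n$ and the characters $\chi_J$. Every $n$
occurs, by Theorem~\ref{thm:local}. Every family $(\chi_J)$ occurs with $n=0$,
because by Lemma~\ref{lem:Psi} a family of one-dimensional modules lifts to an
invertible object of $\cP$.
\end{proof}

\section{The Brauer group of $G$-spectra}\label{sec:global}

We can now carry out the calculation promised in the Introduction. Observe that
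$\BS_p(G)=\Lambda(G,\Z_p)$ if $p$ does not divide $|G|$.

\begin{theorem}\label{thm:main}
For every finite group $G$ there is an exact sequence
\[
\Pic(\Sp^G)\to\Lambda(G,\Z)\xrightarrow{\ \delta\ }
\bigoplus_p\frac{\Lambda(G,\Z_p)}{\BS_p(G)}\to\Br(\Sp^G)\to\Ex_2(G)\to0,
\]
where $\delta$ is induced by the inclusions $\Z\subset\Z_p$. The last surjection
splits, so that
\[
\Br(\Sp^G)\cong\coker\delta\ \oplus\ \Ex_2(G).
\]
\end{theorem}
\begin{proof}
Put $N=2|G|$ and let $p$ range over the prime divisors of $N$. Write $\cC[1/N]$ and
$\cC_{\Q_p}$ for $\cC_R$ with $R=\Sph[1/N]$ and $R=H\Q_p$. We claim that
\begin{equation}\label{eq:fracture}
\mathbf{Br}(\Sp^G)\simeq
\mathbf{Br}(\cC[1/N])\times_{\prod_p\mathbf{Br}(\cC_{\Q_p})}\prod_p\mathbf{Br}(\cC_p).
\end{equation}
The map $\Sph\to\prod_p\Sph_p$ is an equivalence modulo $N$. So presentable stable
categories satisfy Beauville--Laszlo gluing for this square of rings
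\cite[\S7.4]{SAG}, and hence so do invertible $\Sp^G$-linear categories. It remains
to see that the glued category, which is the pullback of its pieces, is compactly
generated when they are. As generators we may take the pairs $(0,Y/N)$ with $Y$
compact, together with the pairs $(X\vee\Sigma X,Y')$, where $X$ is compact and $Y'$
is a compact lift of the image of $X\vee\Sigma X$. Such lifts exist
by~\cite{Thomason}. This proves \eqref{eq:fracture}.

When $|G|$ is invertible in $R$, geometric fixed points identify $\cC_R$ with
$\prod_{(H)}\mathrm{Fun}(BW_H,\Mod_R)$. By Galois descent (\cite[\S6]{GL},
\cite[\S3]{Mor}), the Brauer space of the factor indexed by $H$ is the space of maps
from $BW_H$ to the Brauer space of $R$. For $R=\Sph[1/N]$ or $H\Q_p$, the latter space
has $\pi_1=\Z$ and $\pi_2=(\pi_0R)^\times$, and its higher homotopy groups are
uniquely $|G|$-divisible. It follows that
\[
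\Br(\cC_R)=\bigoplus_{(H)}\Big(\Br(\pi_0R)\oplus H^2(W_H;(\pi_0R)^\times)\Big),
\]
and that $\Pic(\cC[1/N])=\Lambda(G,\Z)$ and $\Pic(\cC_{\Q_p})=\Lambda(G,\Z_p)$.

\begin{lem}\label{lem:generic}
The map $\Br(\cC_p)\to\Br(\cC_{\Q_p})$ takes values in
$\bigoplus_{(H)}H^2(W_H;\Z_p^\times)$. It is injective for odd $p$ and zero for $p=2$.
\end{lem}
\begin{proof}
Represent a class by $A=\End(X)$ for a progenerator $X$. Then $\phi^HA$ is a matrix
algebra over $\Z_p$ with an action of $W_H$. The $H$-component of the image is its
class $\alpha_H\in H^2(W_H;\Z_p^\times)$. For odd $p$ the reductions of the classes
$\alpha_J$ already determine the class of $A$, by Theorem~\ref{thm:local}.

Let $p=2$ and let $P$ be a Sylow $2$-subgroup of $W_H$. The Brauer quotient
$(\phi^HA)(P)$ is a nonzero Azumaya algebra over $\mathbb{F}_2$, hence a matrix
algebra. Lift an idempotent of rank one to an idempotent $i\in(\phi^HA)^P$, of rank
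$r$ say. Then $i(\phi^HA)i$ is a permutation module of rank $r^2$ with
one-dimensional Brauer quotient, so $r$ is odd. It defines a projective
representation of degree $r$ and class $\alpha_H|_P$. Taking determinants gives
$r\alpha_H|_P=0$. Since $H^2(W_H;\Z_2^\times)$ is a $2$-group, we conclude that
$\alpha_H=0$.
\end{proof}

Suppose that $a\in\Br(\cC[1/N])$ and $b_p\in\Br(\cC_p)$ have the same image in
$\Br(\cC_{\Q_p})$ for each $p$. The components of $a$ in $\Br(\Z[1/N])$ split at every
finite place, so they vanish by class field theory. Next,
$\Z[1/N]^\times=\{\pm1\}\times\prod_pp^\Z$. Lemma~\ref{lem:generic} and the $p$-adic
valuations show that the remaining components lie in the groups $H^2(W_H;\{\pm1\})$.
As $\{\pm1\}$ is a direct factor of $\Q_2^\times$, the case $p=2$ of the lemma gives
$a=0$. Then $b_p=0$ for odd $p$, while $b_2$ is an arbitrary element of
$\Br(\cC_2)=\Ex_2(G)$. Together with Proposition~\ref{prop:Pic}, this turns the
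Mayer--Vietoris sequence of \eqref{eq:fracture} into the sequence of the theorem.

For the splitting it suffices to lift each $x\in\Ex_2(G)$ to a class killed by $2$.
By Proposition~\ref{prop:stable} and Theorem~\ref{thm:local}, $x$ is represented by a
graded twisted form $\cD$ of $\cC_2$ admitting a graded equivalence
$\cD\otimes\cD\simeq\cC_2$. By Lemma~\ref{lem:generic} there is an equivalence
$\tau\colon\cD_{\Q_2}\simeq\cC_{\Q_2}$, which we may take to respect degrees on all
geometric fixed points. The pair $(\cD,\tau)$ is a point of the fibre of
$\mathbf{Br}(\cC_2)\to\mathbf{Br}(\cC_{\Q_2})$, and \eqref{eq:fracture} maps this fibre to
$\mathbf{Br}(\Sp^G)$. Its square is $\cC_2$, trivialized by multiplication by some
$(0,\chi)\in\Lambda(G,\Z_2)$. We must show that $\chi=1$.

Let $X$ be a progenerator of $\cD$, and let $V_H$ be the $\Q_2W_H$-module
$\pi_0\Phi^H\tau X$. The object $X\otimes X$ corresponds to a progenerator $M$ of
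$\cC_2$, and
\[
V_H\otimes V_H\cong\chi_H\otimes\phi^HM\otimes\Q,\qquad
V_H\otimes V_H^*\cong\phi^H\End(X)\otimes\Q.
\]
Let $g\in W_H$ have $2$-power order and put $r=\dim V_{\langle H,g\rangle}>0$. By
\eqref{eq:trace},
\[
\tr(g\mid V_H)^2=\chi_H(g)r^2,\qquad\tr(g\mid V_H)\tr(g^{-1}\mid V_H)=r^2.
\]
Inversion of the $2$-power roots of unity is a Galois automorphism over $\Q_2$, so
$g$ and $g^{-1}$ have the same trace. Hence $\chi_H(g)=1$. As $\chi_H$ takes values in
$\{\pm1\}$, it is trivial.
\end{proof}

\begin{cor}\label{cor:pgroup}
For a finite $p$-group $P$ we have $\Br(\Sp^P)\cong D(P)/D^\Omega(P)$. This group is
zero if $p$ is odd, and is $(\Z/2)^{e(P)}$ if $p=2$.
\end{cor}
\begin{proof}
Only the prime $p$ contributes to the target of $\delta$, and
$\Lambda(P,\Z)=\Lambda(P,\Z_p)$. So $\delta$ is surjective. Now use
Theorem~\ref{thm:Bouc}(c).
\end{proof}

\begin{cor}\label{cor:rank}
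The group $\Br(\Sp^G)$ is finitely generated, of rank
$\sum_{(H)}\max\{\nu(H)-1,0\}$. It is infinite if and only if $G$ has a section
$C_{pq}\times C_{pq}$ for distinct primes $p$ and $q$.
\end{cor}
\begin{proof}
Finite generation is clear from Theorem~\ref{thm:main}. Let
$\Theta_p\subseteq\Hom(C(G),\Q)$ be the span of the $\theta_{K/L}$ with
$K/L\cong C_p\times C_p$. The rank of $\coker\delta$ is
$\sum_p\dim\Theta_p-\dim\sum_p\Theta_p$.

Choose one such functional $\theta_K^p$ for each conjugacy class of subgroups $K$
having a quotient $C_p\times C_p$. It is $p\,n(K)$ plus terms involving smaller
subgroups, so these functionals are independent. By Lemma~\ref{lem:extend}, applied
to the groups $S_J$, they form a basis of $\Theta_p$. Thus
$\sum_p\dim\Theta_p=\sum_{(K)}\nu(K)$.

Suppose that $\theta^p_K=\theta_{K/L}$ and $\theta^q_K=\theta_{K/L'}$ with $p\neq q$. The
subgroup lattice of $K/(L\cap L')$ is the product of those of $K/L$ and $K/L'$.
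Expanding $\theta_{K/L}\otimes\theta_{K/L'}$ in the two possible ways shows that
$q\theta_K^p-p\theta_K^q$ is a combination of functionals attached to sections of
proper subgroups of $K$. By induction on $|K|$, the space $\sum_p\Theta_p$ has a basis
with one element for each class of subgroups with $\nu(K)\geq1$. The formula follows,
and the last assertion restates the condition that some $\nu(H)\geq2$.
\end{proof}

The same count shows that $\ker\delta$ has rank equal to the number of classes of
subgroups with cyclic abelianization. This agrees with the theorem of tom Dieck and
Petrie on homotopy representations~\cite{tDP}.

\begin{example}
For quaternion groups, $\Br(\Sp^{Q_8})=0$ and $\Br(\Sp^{Q_{2^m}})\cong\Z/2$ when
$m\geq4$. So $Q_{16}$-equivariant stable homotopy theory has exactly one nontrivial
twisted form. It becomes trivial on every proper subgroup, on geometric fixed points
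for every proper quotient, and after inverting $2$.
\end{example}

\begin{example}
Let $G=C_6$. The characters $\chi_1$ and $\chi_{C_3}$ are signs, and the others are
trivial. The $2$-component of $\delta$ is surjective. On its kernel $n$ is arbitrary,
while $\chi_1=(-1)^{n(1)-n(C_2)}$ and $\chi_{C_3}=(-1)^{n(C_3)-n(G)}$. The target of
the $3$-component is $(\Z/2)^3$, with coordinates $n(1)-n(C_3)$, $n(C_2)-n(G)$ and
$\chi_1\chi_{C_3}$. On that kernel the third coordinate is the sum of the first two.
Hence $\Br(\Sp^{C_6})\cong\Z/2$.
\end{example}

\begin{example}
Let $G=P\times Q$, where $P$ is a $p$-group and $Q$ is a $q$-group for distinct odd
primes. Then $\Lambda(G,\Z)=C(P)\otimes C(Q)$. Normalizers act on $p$-sections through
$p$-groups, so they fix the classes $e_{K/L}(n)$. Let $c(P)$ be the number of
conjugacy classes of nontrivial subgroups of $P$, and put
$X_p(Q)=\bigoplus_{(J)}\Hom(N_Q(J)/J,\Fp^\times)$. Then
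$\Lambda(G,\Z_p)/\BS_p(G)\cong(D(P)\otimes C(Q))\oplus X_p(Q)^{c(P)}$, and therefore
\[
\Br(\Sp^{P\times Q})\cong\big(D(P)\otimes D(Q)\big)\oplus X_p(Q)^{c(P)}\oplus X_q(P)^{c(Q)}.
\]
Since $D(C_p)=\Z/2$, the Brauer groups for $C_{15}$ and $C_{21}$ are $\Z/2$ and $\Z/6$.
\end{example}

\section{Future directions}

Corollary~\ref{cor:pgroup} has an unexpected consequence. The simple modules counted
by $e(P)$ are exactly those with Schur index $2$ which split at the prime $2$.
Comparison with Carter's calculation of lower $K$-groups~\cite{Carter} gives an
abstract isomorphism
\[
\Br(\Sp^P)\cong K_{-1}(\Z P)
\]
for every $p$-group. This does not hold for all finite groups, since
$K_{-1}(\Z C_6)\cong\Z$. Negative $K$-groups do appear in the proof of
Theorem~\ref{thm:progen}, as the obstruction to extending a compact object across an
isotropy type.

\begin{prob}
Construct a natural isomorphism $\Br(\Sp^P)\cong K_{-1}(\Z P)$ without using the
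classification of endo-permutation modules.
\end{prob}

By Theorem~\ref{thm:progen} and Proposition~\ref{prop:lift}, which do not depend on
that classification, a solution would lead to a new proof of Bouc's theorem that the
Dade group over $\Fp$ is generated by relative syzygies when $p$ is odd.

Two extensions of Theorem~\ref{thm:main} seem worth pursuing. For a compact Lie group
there are infinitely many isotropy types and the endomorphism algebras of the objects
$Z$ are no longer discrete, so the induction of Section~\ref{sec:Morita} needs a new
idea. For periodic coefficients such as $KU_G$, one would like to know how the classes
found here interact with Azumaya algebras of the kind discovered in~\cite{BL}.

\end{document}
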